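# Kähler Roots and Symplectic Resolutions

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove Okounkov's conjecture on the quantum cohomology of conical symplectic resolutions. It states that the quantum part of multiplication by a divisor is a finite sum of Steinberg correspondences, with coefficients proportional to $q^\alpha/(1-q^\alpha)$. More generally, we show that any projective birational contraction of a smooth symplectic variety has only finitely many non-zero two-point Gopakumar–Vafa classes in genus zero. No group action or quiver description is used.

The main tool is a multiple cover formula in characteristic $p$. In degrees divisible by $p$, the virtual class of the twistor family equals the virtual class of the maps that factor through Frobenius. We combine this with a rationality theorem, proved by a dimension count on spaces of formal arcs.

## Chapter I. Introduction

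### 1.1 Overview

This paper is about rational curves in **symplectic resolutions**. We use this term for a projective birational morphism
$$\pi:X\longrightarrow X_0$$
from a smooth connected complex variety of dimension $2n$, carrying a closed non-degenerate 2-form $\omega$, to a normal quasi-projective variety. The resolution is **conical** if $X_0$ is affine and a $\mathbb C^*$-action contracts it to a point, while scaling $\omega$ by a non-trivial character $\hbar$.

For cyclic quiver varieties, Neguț (2015) factored the quantum toroidal algebra and its $R$-matrix into pieces governed by the roots $[i;j)$ of the quiver. A general symplectic resolution has no quiver. One expects its roots to be supplied instead by curve counting, in the following way.

Fix line bundles that form a basis of $\operatorname{Pic}X$ modulo numerical equivalence on contracted curves. All line bundles on $X$ will be taken in the group they generate. We write $\Lambda$ for the dual lattice of curve classes. In the conical case, $\Lambda$ is $H_2(X,\mathbb Z)$ modulo torsion.

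The **Steinberg variety** $\mathsf{St}=X\times_{X_0}X$ has dimension $2n$ (Kaledin 2006). Let $\mathcal S=A_{2n}(\mathsf{St})$ be the $\mathbb Q$-span of its top-dimensional components. For $\beta\ne0$, the reduced virtual class of the space of contracted stable maps gives a correspondence
$$\mathsf G_\beta=\operatorname{ev}_*[\overline M_{0,2}(X,\beta)]^{\rm red}\in\mathcal S .$$
For conical $X$, Braverman, Maulik and Okounkov (2011) showed that equivariant quantum multiplication by a divisor $D$ is
$$D\star\ =\ D\cup\ +\ \hbar\sum_\beta(D\cdot\beta)\,q^\beta\,\mathsf G_\beta. \tag{1.1}$$
They expected this series to be rational. Okounkov (2017, §2.3.4) conjectured its precise shape, and we prove his conjecture.

**Theorem 1.1.** *For every conical symplectic resolution there are a finite set $\Delta_+\subset\Lambda$ of effective classes and elements $\mathsf N_\alpha\in\mathcal S$ such that, for all divisors $D$,*
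$$D\star\ =\ D\cup\ +\ \hbar\sum_{\alpha\in\Delta_+}(D\cdot\alpha)\,\frac{q^\alpha}{1-q^\alpha}\,\mathsf N_\alpha. \tag{1.2}$$

In particular, the quantum connection is algebraic, and its only singularities on the Kähler torus are simple poles along the divisors $q^\alpha=1$. The conjecture is usually stated after a change of signs $q^\beta\mapsto(-1)^{\kappa\cdot\beta}q^\beta$. The two statements are equivalent, because $\frac{-x}{1+x}=\frac{2x^2}{1-x^2}-\frac{x}{1-x}$.

Formula (1.2) was previously obtained by computing the operators in particular families:

- Hilbert schemes of the plane (Okounkov–Pandharipande 2010);
- cotangent bundles of flag varieties (Braverman–Maulik–Okounkov 2011, Su 2016);
- hypertoric varieties (McBreen–Shenfeld 2013);
- quiver varieties (Maulik–Okounkov 2019);
- resolutions of slices in affine Grassmannians (Danilenko 2022).

Our proof does not compute the operators, and it does not use the conical action. As in Klemm–Pandharipande (2008), define the **Gopakumar–Vafa correspondences** by
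$$\mathsf G_\beta=\sum_{k\mid\beta}\frac1k\,\mathsf N_{\beta/k},\qquad\text{that is,}\qquad\mathsf N_\beta=\sum_{k\mid\beta}\frac{\mu(k)}k\,\mathsf G_{\beta/k}. \tag{1.3}$$
Call $\alpha$ a positive **Kähler root** if $\mathsf N_\alpha\neq0$. Substituting (1.3) in (1.1) gives (1.2) with a possibly infinite sum. So Theorem 1.1 is a special case of the following.

**Theorem 1.2.** *Every symplectic resolution has finitely many Kähler roots.*

This includes birational contractions of projective hyperkähler manifolds of any deformation type. The proof rests on two results. In both, $L$ is a $\pi$-very ample line bundle.

**Theorem 1.3.** *There is a finite set of primes $S_L$ such that, whenever a prime $p\notin S_L$ divides $L\cdot\beta$,*
$$\mathsf G_\beta=\frac1p\,\mathsf G_{\beta/p}.$$
*The right hand side is $0$ if $\beta/p\notin\Lambda$.*

**Theorem 1.4.** *Let $\mathsf a_d=d\sum_{L\cdot\beta=d}\mathsf G_\beta$. Then $\sum_{d\ge1}\mathsf a_dq^d$ is a rational function of $q$.*

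Theorem 1.3 is an exact equality of cycles, and it is what forces the poles to be roots of unity. We prove it by reducing the target modulo $p$. Frobenius structures and $p$-curvature have been applied to the quantum connection itself by Kontsevich–Schwarz–Vologodsky (2006), Lee (2023), Etingof–Varchenko (2024) and Bai–Lee–Pomerleano (2026).

Several of our ingredients come from elsewhere. Twistor families and their reduction modulo $p$ are due to Kaledin (2008), who used them to construct tilting bundles. Localization by a cosection is due to Kiem and Li (2013). The proof of Theorem 1.4 uses a divisor relation of the kind found by Lee and Pandharipande (2004), and an approach to formal arcs inspired by Drinfeld (2018).

The rest of this Chapter fixes conventions. Chapter II introduces twistor families. Chapters III and IV prove Theorems 1.3 and 1.4, and are independent of each other. Chapter V deduces Theorem 1.2 and locates the roots. Technical statements are labeled as Exercises, and all of them are proved in Chapter VI.

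### 1.2 Basic notions on virtual classes

Chow groups have rational coefficients. For stacks, they are those of Edidin–Graham (1998) and Kresch (1999). We write $\mathfrak M$ for the stack of two-pointed prestable curves of genus $0$, which is smooth of dimension $-1$.

We describe a relative perfect obstruction theory by its dual $\mathbb T$, a complex in degrees $0,1$. It defines a **virtual pull-back**, which is a bivariant class. Virtual pull-backs compose along compatible triangles of obstruction theories, and only the truncated cotangent complexes enter here (Behrend–Fantechi 1997, Kim–Kresch–Pantev 2003, Manolache 2012a). These facts hold in any characteristic. They also hold over a discrete valuation ring, so virtual classes commute with specialization (Poma 2015).

A **cosection** is a map $\sigma:h^1(\mathbb T)\to\mathcal L$ to a line bundle. We say that it **kills obstructions** if it annihilates the obstruction class of every square-zero extension problem over an affine scheme.

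**Exercise 1.5.** If $\sigma$ is surjective and kills obstructions, then the fiber $\mathbb T^{\rm red}$ of $\mathbb T\to\mathcal L[-1]$ is a perfect obstruction theory, and $[\,\cdot\,]^{\rm vir}=c_1(\mathcal L)\cap[\,\cdot\,]^{\rm red}$.

In characteristic $p$, stable maps may have non-reduced automorphism groups. Their moduli stack is still representable over $\mathfrak M$. For a projective family of targets, it is a quotient stack with finite diagonal, proper over the base (Abramovich–Oort 2001).

**Exercise 1.6.** Let $e:\mathcal M\to Y$ be a proper map from a quotient stack with finite diagonal to a scheme, over a field. There is a unique push-forward $e_*$ such that $e_*h_*=(eh)_*$ for all finite maps $h$ from schemes to $\mathcal M$. For families over a discrete valuation ring, it commutes with specialization.

## Chapter II. Twistor Families

### 2.1 Definition of twistor families

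Theorems 1.2–1.4 are local on $X_0$, because a top-dimensional cycle is determined by its restrictions to an open cover. Moreover, $\mathsf G_\beta$ does not depend on $\omega$. Indeed, by the formula of Siebert (2004), a virtual or reduced class depends only on the moduli stack and on the $K$-theory class of the obstruction theory.

On the formal neighborhood of any fiber of $\pi$, the form $\omega$ is exact (Kaledin 2006, Corollary 2.8). By the theorem on formal functions, a formal primitive can be approximated to second order by an algebraic 1-form $\theta$. Then $d\theta$ is non-degenerate near that fiber. So in Chapters II–IV we may assume that **$X_0$ is affine and $\omega$ is exact**.

**Definition 2.1.** A **twistor family** over a field consists of maps of finite type
$$\mathcal X\xrightarrow{\ \pi\ }\mathcal X_0\xrightarrow{\ t\ }\mathbb A^1$$
and an ample line bundle $L$ on $\mathcal X$, with the following properties.

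1. The scheme $\mathcal X_0$ is affine. The map $\pi$ is projective, and is an isomorphism over $t\ne0$.
2. The scheme $\mathcal X$ is smooth over $\mathbb A^1$, of relative dimension $2n$.
3. If $h_{ij}$ are transition functions of $L$, there are local relative 1-forms $\theta_i$ with
$$\theta_j-\theta_i=t\,d\log h_{ij},$$
such that the relative 2-form $\omega=d\theta_i$ is non-degenerate.

We call $(\theta_i)$ a **$t$-connection**, and write $T$ for the relative tangent bundle.

**Exercise 2.2.** For every very ample $L$ on $X$, there is a twistor family over $\mathbb C$ whose fiber at $t=0$ is $(X\to X_0,L)$. We may take $\mathcal X$ connected and $\pi_*\mathcal O=\mathcal O$.

### 2.2 The obstruction formula

Let $I\subset A'$ be a square-zero ideal, let $A=A'/I$, and let $t\in A'$. Let $Y'$ be a proper flat family of curves over $A'$, possibly with non-reduced fibers, and let $Y$ be its restriction to $A$. A map $f:Y\to\mathcal X$ over $t$ has an obstruction $\operatorname{ob}(f)\in H^1(Y,f^*T\otimes I)$ to being extended to $Y'$. Contracting with $\omega$ and pulling back by $f$ gives a map $\iota_\omega:f^*T\to\Omega^1_{Y/A}$.

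**Lemma 2.3.** *If $\mathcal L'$ is a lift of $f^*L$ to $Y'$, then*
$$\iota_\omega\operatorname{ob}(f)=-t\,[d\log\mathcal L']\qquad\text{in}\quad H^1\big(Y',\ \Omega^1_{Y'/A'}/d\mathcal O_{Y'}\big).$$

*Proof.* Choose local extensions $f_i$ of $f$. Their differences $\delta_{ij}=f_j-f_i$ represent $\operatorname{ob}(f)$. Cartan's formula gives
$$f_j^*\theta_j-f_i^*\theta_i=\iota_\omega\delta_{ij}+d\big(\theta_j(\delta_{ij})\big)+t\,d\log f_i^*h_{ij}.$$
The left side is a coboundary. The transition functions of $\mathcal L'$ have the form $f_i^*h_{ij}\cdot(1+e_{ij})$ with $e_{ij}\in I\mathcal O_{Y'}$. Finally, $d\log(1+e_{ij})=de_{ij}$ is exact. ∎

The lift $\mathcal L'$ always exists, since curves have no $H^2$.

Every non-constant stable map to $\mathcal X$ lands set-theoretically in $X$, so it has a class $\beta\in\Lambda$. The stack $\overline M_{0,2}(\mathcal X,\beta)$ has the obstruction theory $R\Gamma(f^*T)$ relative to $\mathfrak M\times\mathbb A^1_t$. Its virtual dimension is $2n$.

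Lemma 2.3 with $I=0$ shows that $t\cdot(L\cdot\beta)=0$ on this stack. Over $\mathbb C$, the stack therefore equals $\overline M_{0,2}(X,\beta)$. Its obstruction theory relative to $\mathfrak M$ has class $R\Gamma(f^*T_X)+\mathcal O$, as does the reduced theory of $X$. Siebert's formula gives the familiar identity
$$\mathsf G_\beta=\operatorname{ev}_*[\overline M_{0,2}(\mathcal X,\beta)]^{\rm vir}. \tag{2.1}$$

## Chapter III. The Frobenius Morphism

### 3.1 Inseparable maps

Until Section 3.5, $\mathcal X$ is a twistor family over an algebraically closed field of odd characteristic $p$, and we assume that $p\mid L\cdot\beta$. Write $M=\overline M_{0,2}(\mathcal X,\beta)$.

For a family $C$ of prestable curves of genus $0$, let $F:C\to C'$ be the relative Frobenius. It is a homeomorphism, so we regard $\mathcal O_{C'}$ as a subsheaf of $\mathcal O_C$, and we set
$$\mathcal B=\mathcal O_C/\mathcal O_{C'}.$$
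Duality gives an $\mathcal O_{C'}$-linear trace map $\operatorname{Tr}:K_C\to K_{C'}$ of dualizing sheaves. On the smooth locus this is the Cartier operator, so it kills exact forms.

Let $Z$ be the stack of pairs $(C,g)$, where $C\in\mathfrak M$ and $g:C'\to\mathcal X$ is a stable map of class $\beta/p$. It is empty if $\beta/p\notin\Lambda$. It has the obstruction theory $R\Gamma(g^*T)$ relative to $\mathfrak M\times\mathbb A^1_t$.

**Exercise 3.1.** (a) The sheaf $\mathcal B$ is flat over the base. On a geometric fiber with components $C_v'$, it is $\bigoplus_v\mathcal O_{C_v'}(-1)^{\oplus(p-1)}$. The pairing $\operatorname{Tr}(a\,db)$ on $\mathcal B$ is non-degenerate on the smooth locus.

(b) The map $i:Z\to M$, $g\mapsto g\circ F$, is a closed embedding. Its geometric points are the maps whose differential vanishes on every component.

The main result of this Chapter is the following.

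**Theorem 3.2.** *We have $[M]^{\rm vir}=i_*[Z]^{\rm vir}$.*

### 3.2 Degenerating the source curve

Let $C_\epsilon$ be the family of curves over $\mathfrak M\times\mathbb A^1_\epsilon$ with structure sheaf
$$\mathcal O_{C_\epsilon}=\mathcal O_{C'}[\epsilon]+\epsilon\,\mathcal O_C[\epsilon]\ \subset\ \mathcal O_C[\epsilon].$$
It is proper, and it is flat by Exercise 3.1. For $\epsilon\neq0$ it is $C$. For $\epsilon=0$ it is the split square-zero extension $\mathcal O_{C'}\oplus\mathcal B$.

Let $\mathcal D$ be the stack of maps $f:C_\epsilon\to\mathcal X$ over $t$ whose composition with $C\to C_\epsilon$ belongs to $M$. It has the obstruction theory $R\Gamma(C_\epsilon,f^*T)$ relative to $\mathfrak M\times\mathbb A^1_t\times\mathbb A^1_\epsilon$.

Rescaling $\epsilon$ gives an action of $\mathbb G_m$ on $\mathcal D$. The open part $\epsilon\ne0$ is $M\times\mathbb G_m$. The maps that factor through $C'$ form a closed substack
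$$j:Z\times\mathbb A^1_\epsilon\hookrightarrow\mathcal D.$$

A map from a split square-zero extension consists of a map and a derivation. So the fiber of $\mathcal D$ at $\epsilon=0$ is
$$V=\{(C,g,u)\ :\ (C,g)\in Z,\ \ u\in H^0(g^*T\otimes\mathcal B)\}.$$
The group $\mathbb G_m$ scales $u$ by a generator $\chi$ of its character group. We set $z=c_1(\chi)$.

Since the universal curve over $Z$ is projective, we can represent $R\Gamma(g^*T\otimes\mathcal B)$ by a complex of vector bundles $V^0\to V^1$. These have equal rank, by Exercise 3.1 and $c_1(T)=0$. Then $V$ is the zero locus of the tautological section of $V^1$ on the total space of $V^0$.

This description also holds for the derived mapping stacks. It is therefore compatible with the obstruction theories, whose triangle is induced by
$$0\to g^*T\otimes\mathcal B\to f^*T\to g^*T\to0. \tag{3.1}$$

### 3.3 The cosection

Take local sections $a=a_0+\epsilon a_1$ and $b=b_0+\epsilon b_1$ of $\mathcal O_{C_\epsilon}$, with $a_0,b_0\in\mathcal O_{C'}$. In $K_C[\epsilon]$ we have
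$$a\,db=\epsilon\,d(a_0b_1)+\epsilon^2a_1\,db_1.$$
We may therefore divide the trace by $\epsilon^2$, and obtain a map
$$\tau:\Omega^1_{C_\epsilon}\to K_{C'}[\epsilon],\qquad\tau(a\,db)=\operatorname{Tr}(a_1\,db_1).$$
It is $\mathcal O_{C'}[\epsilon]$-linear and kills exact forms. Write $\int$ for the trace on $H^1(K_{C'})$, and define a cosection on $\mathcal D$ by
$$\sigma(\delta)=\int\tau(\iota_\omega\delta),\qquad\delta\in H^1(C_\epsilon,f^*T).$$
It is $\mathbb G_m$-equivariant as a map to the character $\chi^2$.

**Lemma 3.3.** *The cosection $\sigma$ kills obstructions. It is surjective on $\mathcal D^\circ=\mathcal D\setminus(Z\times\mathbb A^1_\epsilon)$. At points of $V^\circ=V\setminus Z$, its restriction to $H^1(g^*T\otimes\mathcal B)$ is already surjective.*

*Proof.* By Lemma 2.3,
$$\sigma(\operatorname{ob}(f))=-t\int\tau(d\log\mathcal L').$$
The integral defines a function on the Picard stack of $C_\epsilon$, which is smooth over $\mathfrak M\times\mathbb A^1_\epsilon$. Consider the open and closed part where the pull-back of $\mathcal L'$ to $C$ has degree $L\cdot\beta$. For $\epsilon\neq0$, the function there equals $\pm\epsilon^{-2}(L\cdot\beta)=0$. By smoothness over $\mathbb A^1_\epsilon$, it vanishes on that whole part. Hence $\sigma$ kills obstructions.

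For $\epsilon\ne0$, Serre duality identifies $\sigma$ with a non-zero multiple of the section $\omega(\cdot,df)$ of $f^*T^\vee\otimes K_C$. By Exercise 3.1(b), this section is non-zero outside $Z$.

For $\epsilon=0$, the restriction of $\sigma$ to $H^1(g^*T\otimes\mathcal B)$ is induced by the homomorphism
$$g^*T\otimes\mathcal B\to K_{C'},\qquad\delta\mapsto\sum_{k,l}\omega_{kl}(g)\operatorname{Tr}(\delta^k\,du^l).$$
If $u\neq0$, this homomorphism is non-zero by Exercise 3.1(a). By Serre duality, so is the induced functional. ∎

### 3.4 The localization formula

*Proof of Theorem 3.2.* We work $\mathbb G_m$-equivariantly. Exercise 1.5 and Lemma 3.3 give $[\mathcal D^\circ]^{\rm vir}=2z\,[\mathcal D^\circ]^{\rm red}$. Extend $[\mathcal D^\circ]^{\rm red}$ to a class $\eta$ on $\mathcal D$. The excision sequence yields
$$[\mathcal D]^{\rm vir}=j_*\lambda(z)+2z\,\eta \tag{3.2}$$
for some $\lambda(z)\in A_*^{\mathbb G_m}(Z\times\mathbb A^1)=A_*(Z)[z]$.

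First restrict (3.2) to $\epsilon\ne0$. The quotient of this locus by $\mathbb G_m$ is $M$, and $z$ vanishes there. Hence
$$[M]^{\rm vir}=i_*\lambda(0). \tag{3.3}$$

Next apply the Gysin map at $\epsilon=0$ to (3.2), and push forward from $V$ to the total space of $V^0$. The equivariant Chow group of that total space is $A_*(Z)[z]$. In it we obtain
$$e(V^1\chi)\cap[Z]^{\rm vir}=e(V^0\chi)\cap\lambda(z)+2z\,\eta_0(z), \tag{3.4}$$
where $e$ is the Euler class. Away from the zero section, $\eta_0$ restricts to the push-forward of $[V^\circ]^{\rm red}$.

Let $\varpi:\mathbb PV=[V^\circ/\mathbb G_m]\to Z$ be the projection. The two Euler classes in (3.4) are monic polynomials in $z$ of the same degree. By the projective bundle formula, the coefficient of $z^{-1}$ in $\eta_0(z)/e(V^0\chi)$ is $\varpi_*[\mathbb PV]^{\rm red}$. Divide (3.4) by $e(V^0\chi)$, expand in $z^{-1}$, and take the constant term:
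$$[Z]^{\rm vir}=\lambda(0)+2\,\varpi_*[\mathbb PV]^{\rm red}. \tag{3.5}$$

It remains to show that the last term vanishes, for which we argue as in Manolache (2012b). By the last assertion of Lemma 3.3, we may reduce the relative term of (3.1) by $\sigma$. This gives a perfect obstruction theory for $\varpi$, compatible with the reduced theory of $\mathbb PV$ and the theory of $Z$. Thus
$$[\mathbb PV]^{\rm red}=\varpi^![Z]^{\rm vir}.$$
The virtual relative dimension is $0$: reduction adds one, and the quotient by $\mathbb G_m$ subtracts one. So $\varpi_*\varpi^!$ is a bivariant class of degree $0$ on $Z$. Such a class is multiplication by a locally constant number, which can be computed at a geometric point.

At a point $(C,g)$, let $H^k=H^k(g^*T\otimes\mathcal B)$ and $h=\dim H^0=\dim H^1$. The fiber of $\varpi$ is $\mathbb P^{h-1}$, and its obstruction bundle is the kernel of a surjection $H^1\otimes\mathcal O(1)\to\mathcal O(2)$. The number we need is therefore
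$$[x^{h-1}]\ \frac{(1+x)^h}{1+2x}=\frac{1-(-1)^h}2.$$
By Exercise 3.1(a), $h$ is divisible by $p-1$, so it is even. The number is $0$, and the Theorem follows from (3.3) and (3.5). ∎

### 3.5 From characteristic $p$ to characteristic $0$

Let $M'=\overline M_{0,2}(\mathcal X,\beta/p)$. The map $\Phi:Z\to M'$, $(C,g)\mapsto(C',g)$, is a base change of the Frobenius morphism of $\mathfrak M$. Hence it is flat, and $[Z]^{\rm vir}=\Phi^*[M']^{\rm vir}$. It also commutes with evaluation.

**Exercise 3.4.** For every $\xi\in A_*(M')$ we have $\operatorname{ev}_*\Phi^*\xi=p^{\dim\mathfrak M}\operatorname{ev}_*\xi=\frac1p\operatorname{ev}_*\xi$.

Together with Theorem 3.2, this gives
$$\operatorname{ev}_*[M]^{\rm vir}=\tfrac1p\operatorname{ev}_*[M']^{\rm vir}. \tag{3.6}$$

*Proof of Theorem 1.3.* Take the twistor family of Exercise 2.2. Define it over a finitely generated ring $R\subset\mathbb C$, together with our basis of line bundles on $X$ and the components of $\mathsf{St}$. After inverting an element of $R$, we may assume the following.

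- Every fiber is a twistor family.
- Every fiber of $\mathsf{St}$ has dimension $2n$.
- The top components of $\mathsf{St}$ stay distinct, geometrically integral and $2n$-dimensional in every fiber.

Let $S_L$ consist of $2$ and the primes that are invertible in $R$. This set is finite and does not depend on $\beta$.

For $p\notin S_L$, choose a discrete valuation ring between $R$ and its fraction field, with residue characteristic $p$. Specialization is injective on $\mathcal S$. By (2.1) and Exercise 1.6, it takes $\mathsf G_\beta-\frac1p\mathsf G_{\beta/p}$ to the difference of the two sides of (3.6), which is zero. ∎

**Example 3.5.** The twistor family of $T^*\mathbb P^n$ is the total space of $\mathcal O(-1)^{\oplus(n+1)}$. Here Lee, Lin and Wang (2010) computed
$$\mathsf G_d=\frac{(-1)^{(d-1)(n+1)}}{d}\,[\mathbb P^n\times\mathbb P^n].$$
This agrees with Theorem 1.3 for every odd prime.

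## Chapter IV. Formal Arcs and Rationality

### 4.1 A target with free curves

We work over $\mathbb C$, with the family of Exercise 2.2. Let $\Xi_0\subsetneq X_0$ be the closed set over which $\pi$ has positive-dimensional fibers. The map $\mathcal X\to\mathcal X_0$ is an isomorphism away from $\Xi_0$.

We will attach contracted curves to formal arcs that cross $X$. To keep all spaces finite-dimensional, we first change the target away from $X$, so that these arcs close up to free rational curves.

Write $\mathbb P=\mathbb P^{2n+1}$, and choose a dominant map $\rho:\mathcal X_0\to\mathbb A^{2n+1}\subset\mathbb P$. Choose a dense open set $U\subset\{t\neq0\}$ on which $\rho$ is étale and $L$ is trivial. Let $E$ be the quotient of $\mathcal X\sqcup\mathbb P$ that identifies two points of $U\sqcup\mathbb P$ whenever they have the same image in $\mathbb P$.

This is an étale equivalence relation. So $E$ is a smooth quasi-separated algebraic space of finite type, which need not be separated. Define $E_0$ from $\mathcal X_0$ in the same way. The following facts are immediate from the construction.

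- The space $\mathbb P$ is open in $E$ and in $E_0$. The varieties $X\subset E$ and $X_0\subset E_0$ are closed Cartier divisors, disjoint from $\mathbb P$.
- The map $\mathcal X\to E$ is étale, and is an isomorphism over $X$.
- The map $\pi:E\to E_0$ is proper, and is an isomorphism away from $\Xi_0$. The map $\rho$ descends to $E_0$.
- The bundle $L$ descends to a $\pi$-ample bundle on $E$, trivialized on $\mathbb P$.

Let $\mathsf R\subset E$ be the ramification divisor of $\rho:E\to\mathbb P$. Both $\mathsf R$ and $\rho^*\mathcal O(1)$ have degree $0$ on $\pi$-contracted curves, because $K_E|_X$ is trivial.

**Exercise 4.1.** For every $x\in X$ there is a map $f_0:\mathbb P^1\to E$, transverse to $X$ at $f_0(0)=x$, such that $f_0(\mathbb P^1\setminus0)\subset\mathbb P$ and
$$\deg f_0^*\rho^*\mathcal O(1)\ \geq\ \deg f_0^*\mathsf R.$$
Any map $f$ that satisfies this inequality and has $f(\infty)\in\mathbb P$ is **free**, meaning that $f^*T_E$ is globally generated.

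### 4.2 Spaces of lifts

Fix $x$ and $f_0$. The functor $\operatorname{Hom}(\mathbb P^1,E_0)$ is an algebraic space locally of finite type (Hall–Rydh 2019, Theorem 1.2). Let $(B,b_0)$ be an affine étale neighborhood of $\pi f_0$ in it, with universal map $s_b$.

After shrinking $B$, we have $s_b(\infty)\in\mathbb P$ for all $b$. Moreover, the preimage of $X_0$ in $B\times\mathbb P^1$ is then a section $o$, disjoint from $\infty$. Set
$$Y=(B\times\mathbb P^1)\times_{E_0}E,\qquad W=B\times_{X_0}X\subset Y.$$
The scheme $Y$ is projective over $B$, and $Y\setminus W\cong B\times\mathbb A^1$.

Let $\overline H_d$ be the stack of genus $0$ stable maps to the fibers of $Y\to B$ which have degree $1$ over $\mathbb P^1$ and $L$-degree $d$. It is proper over $B$. A point of it consists of the unique lift $f:\mathbb P^1\to E$ of some $s_b$, together with a possibly empty tree of $\pi$-contracted curves attached at $o$.

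An infinitesimal deformation of such a stable map to $\mathbb P^1\times E$ induces a unique deformation of $s_b$. Indeed, contracting the tree takes the structure sheaf to $\mathcal O_{\mathbb P^1}$. So $\overline H_d$ carries the usual obstruction theory of stable maps to $\mathbb P^1\times E$. The forgetful and splitting axioms of Behrend (1997) apply to it, since their proofs use smoothness of the target and not separatedness.

Let $H_d\subset\overline H_d$ be the open locus where the tree is empty. The images of the $H_d$ partition $B(\mathbb C)$ into countably many constructible sets. Therefore
$$H_d=\emptyset\quad\text{for all but finitely many }d. \tag{4.1}$$

Shrink $B$ so that $b_0$ lies in the closure of the image of every component of every $H_d$. By properness, every lift then degenerates to $f_0$ together with a contracted tree. This has two consequences.

First, let $d_0=\deg f_0^*L$. Then $\overline H_d$ is empty for $d<d_0$, and $\overline H_{d_0}=H_{d_0}$.

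Second, every lift has the same degrees as $f_0$ with respect to $\mathsf R$, $\rho^*\mathcal O(1)$ and $K_E$. So every lift is free. Each $H_d$ is therefore smooth of dimension $v=\chi(f_0^*T_E)$, which is also the virtual dimension of $\overline H_d$. Freeness makes $H_d\times\mathbb P^1\to E$ smooth. Taking the preimage of $X$, we see that
$$H_d\to X,\qquad f\mapsto f(o),$$
is smooth.

Let $B'=\{b:s_b(o)\in\Xi_0\}$ and $Y'=Y|_{B'}$. The smoothness just proved gives $\dim B'\le v-1$. It also gives $\dim W\leq v$, because $W$ is covered by the spaces $H_d\times_X\mathsf{St}$ and $\dim\mathsf{St}=\dim X$. We conclude that
$$\dim W\le v,\qquad\dim Y'\le v. \tag{4.2}$$

### 4.3 The divisor relation

Let $\mathcal C_d$ be the universal curve over $\overline H_d$, viewed as the space of maps with one marked point. Define
$$\Theta_d=\operatorname{ev}_*[\mathcal C_d]^{\rm vir}\in A_{v+1}(Y),\qquad\Gamma_d=X\cdot\Theta_d\in A_v(W).$$
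Convolution over $X$ gives a map $\circ:A_v(W)\otimes\mathcal S\to A_v(W)$. The space $A_v(W)$ is finite-dimensional by (4.2).

**Proposition 4.2.** *If $H_d=\emptyset$, then $\Gamma_d=0$ and $\sum_{e\ge1}\Gamma_{d-e}\circ\mathsf a_e=0$.*

*Proof.* Every point of $\overline H_d$ has a non-empty tree, so $\mathcal C_d$ maps to $Y'$. By (4.2), $\Theta_d=0$, and hence $\Gamma_d=0$.

Let $\partial_e\subset\mathcal C_d$ be the boundary divisor where a node separates the parametrized component from a subcurve of degree $e$ containing the marked point. We regard it as a pseudo-divisor, pulled back from the smooth stack of curves with degrees assigned to their components. Put $\partial=\sum_e e\,\partial_e$. Its support maps into $W$.

The splitting axiom expresses $\partial_e\cdot[\mathcal C_d]^{\rm vir}$ by gluing $\mathcal C_{d-e}$ to the space of two-pointed contracted curves of degree $e$. By (2.1), the latter contributes $\sum_{L\cdot\beta=e}\mathsf G_\beta$. Since these cycles are supported on $X\times X$, convolving $\Theta_{d-e}$ with them over $E$ is the same as convolving $\Gamma_{d-e}$ with them over $X$. Thus
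$$\operatorname{ev}_*\big(\partial\cdot[\mathcal C_d]^{\rm vir}\big)=\sum_{e\ge1}\Gamma_{d-e}\circ\mathsf a_e\qquad\text{in }A_v(W). \tag{4.3}$$

Consider the line bundle $P=L^{-1}(d\,X)$ on $Y$. On a fiber of $\mathcal C_d\to\overline H_d$, take a node that cuts off a subcurve of degree $e$. It contributes $-e$ to the degree of $\mathcal O(\partial)$ on the adjacent component inside that subcurve, and $+e$ on the other adjacent component. Summing over nodes, we see that $\mathcal O(\partial)$ and $\operatorname{ev}^*P$ have the same degree on every component. Both are trivialized along $\infty$, and the fibers have genus $0$. So there is a unique isomorphism
$$\mathcal O(\partial)\cong\operatorname{ev}^*P$$
that respects these trivializations.

Let $\widetilde B$ be the normalization of $B'_{\rm red}$, and denote base change to $\widetilde B$ by a tilde. Since $\operatorname{Pic}(\widetilde B\times\mathbb A^1)=\operatorname{Pic}\widetilde B$, the trivialization of $P$ along $\infty$ extends over $\widetilde Y\setminus\widetilde W$. This defines a pseudo-divisor $\mathsf P$ on $\widetilde Y$, supported on $\widetilde W$.

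On $(\widetilde{\mathcal C}_d)_{\rm red}$, the trivializations given by $\partial$ and by $\operatorname{ev}^*\mathsf P$ agree away from the preimage of $\widetilde W$. Indeed, their ratio is a unit on an affine line over a reduced base, and it equals $1$ along a section.

The map $\widetilde{\mathcal C}_d\to\mathcal C_d$ is finite and surjective. So $[\mathcal C_d]^{\rm vir}$ is the push-forward of some $\xi\in A_{v+1}(\widetilde{\mathcal C}_d)$. By (4.2) we have $\operatorname{ev}_*\xi=0$. The projection formula gives
$$\operatorname{ev}_*(\partial\cdot\xi)=\mathsf P\cdot\operatorname{ev}_*\xi=0\qquad\text{in }A_v(\widetilde W).$$
Pushing forward to $W$ shows that (4.3) vanishes. ∎

*Proof of Theorem 1.4.* Put $\Gamma(q)=\sum_d\Gamma_d\,q^{d-d_0}$ and $\mathsf a(q)=\sum_e\mathsf a_eq^e$. By (4.1) and Proposition 4.2, both $\Gamma(q)$ and $\Gamma(q)\circ\mathsf a(q)$ are polynomials.

Since $\overline H_{d_0}=H_{d_0}$, the constant term $\Gamma(0)$ is the image of $[H_{d_0}]$. For $m\in\mathcal S$, the cycle $\Gamma(0)\circ m$ is therefore obtained in two steps. We pull $m$ back along the smooth map $H_{d_0}\times_X\mathsf{St}\to\mathsf{St}$, and push forward along the proper injective map $H_{d_0}\times_X\mathsf{St}\to W$. By (4.2), the result is non-zero whenever some component of $m$ meets $\{x\}\times X$.

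Choose finitely many points $x$, so that every top component of $\mathsf{St}$ meets $\{x\}\times X$ for one of them. Take the direct sum of the corresponding maps $m\mapsto\Gamma(q)\circ m$. This is a matrix of polynomials that is injective at $q=0$ and sends $\mathsf a(q)$ to a polynomial vector. By Cramer's rule, $\mathsf a(q)$ is rational. ∎

## Chapter V. Kähler Roots

### 5.1 Finiteness of the set of roots

We return to an arbitrary symplectic resolution.

**Exercise 5.1.** Let $\sum_{d\geq1}a_dq^d\in\mathbb Q[[q]]$ be a rational function. Suppose that for all but finitely many primes $p$, we have $a_{pd}=a_d$ for all $d$. Then there is an $N\ge1$ such that $\sum_{k\mid d}\mu(k)a_{d/k}=0$ unless $d\mid N$.

*Proof of Theorem 1.2.* We first establish two facts for every $\pi$-very ample $L$.

(i) *If $\alpha$ is a root, then all prime factors of $L\cdot\alpha$ lie in $S_L$.* Indeed, suppose that $p\notin S_L$ divides $L\cdot\alpha$. Then (1.3) and Theorem 1.3 give
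$$\mathsf N_\alpha=\sum_{k\mid\alpha,\ p\nmid k}\frac{\mu(k)}k\Big(\mathsf G_{\alpha/k}-\frac1p\,\mathsf G_{\alpha/pk}\Big)=0.$$

(ii) *We have $\sum_{L\cdot\alpha=d}\mathsf N_\alpha=0$ for all large $d$.* Indeed, Theorem 1.3 gives $\mathsf a_{pd}=\mathsf a_d$ for $p\notin S_L$, and (1.3) gives
$$\sum_{k\mid d}\mu(k)\,\mathsf a_{d/k}=d\sum_{L\cdot\alpha=d}\mathsf N_\alpha .$$
By Theorem 1.4, we may apply Exercise 5.1 to each coordinate.

Next we show that the roots lie on finitely many rays. Choose $\pi$-very ample $L_1,\dots,L_r$ that form a basis of $\Lambda^\vee\otimes\mathbb Q$. Let $S$ be the union of the sets $S_{L_i}$ and $S_{L_i\otimes L_j}$. By (i), for every root $\alpha$ the number
$$y=\frac{L_i\cdot\alpha}{L_i\cdot\alpha+L_j\cdot\alpha}$$
and the number $1-y$ are both $S$-units. The equation $y+y'=1$ has finitely many solutions in $S$-units (Mahler 1933). So the ratios $(L_i\cdot\alpha)/(L_j\cdot\alpha)$ take finitely many values.

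Let $\alpha_1,\dots,\alpha_m$ be the primitive vectors on these rays. By (i), every root has the form $k\alpha_i$, where all prime factors of $k$ lie in $S$.

It remains to rule out cancellation between different rays in (ii). For $i<j$, choose distinct primes $p_{ij}\notin S$ such that $\alpha_i,\alpha_j$ are linearly independent modulo $p_{ij}$. By the Chinese remainder theorem, there is an $L$ with
$$L\cdot\alpha_i\equiv0,\qquad L\cdot\alpha_j\equiv1\pmod{p_{ij}}\qquad\text{for all }i<j.$$
We can make $L$ $\pi$-very ample by tensoring it with a large power of $L_1$ whose exponent is divisible by every $p_{ij}$. Distinct roots now have distinct $L$-degrees, so each sum in (ii) has at most one non-zero term. Hence there are finitely many roots. ∎

This also completes the proof of Theorem 1.1.

### 5.2 Roots and walls

The roots determine the ample cone, and in the conical case they determine the discriminant. For conical $X$, let $X_\lambda$ with $\lambda\in H^2(X,\mathbb C)$ be the fibers of the universal $\mathbb C^*$-equivariant deformation (Namikawa 2008).

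**Proposition 5.2.** *The positive roots generate the cone of contracted curves. If $X$ is conical, then $X_\lambda$ is affine if and only if $\lambda\cdot\alpha\neq0$ for every root $\alpha$.*

*Proof.* Since $\pi$ is birational and $K_X$ is trivial, there is a klt boundary $\Sigma$ with $-(K_X+\Sigma)$ $\pi$-ample. By the cone theorem (Kollár–Mori 1998), the cone of contracted curves is generated by finitely many rational curves.

Let $\beta$ be the smallest class of a rational curve on an extremal ray. Every stable map of class $\beta$ has a single non-constant component, which is birational onto its image. By bend-and-break, only finitely many such curves pass through two distinct points. So evaluation is generically finite on each component of $\overline M_{0,2}(X,\beta)$, and this stack has dimension at most $2n$. Its reduced class is therefore a positive combination of its components. Thus $\mathsf N_\beta=\mathsf G_\beta$ is non-zero and effective.

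Now let $X$ be conical. The case $\lambda=0$ follows from the first part, so take $\lambda\neq0$. If $\lambda\cdot\beta=0$, then $\mathsf G_\beta$ is the limit as $u\to0$ of the corresponding cycles on $X_{u\lambda}$ (Braverman–Maulik–Okounkov 2011). If $X_\lambda$ is affine, these cycles vanish, and no root is orthogonal to $\lambda$.

Otherwise, let $\beta$ be the class of a rational curve of minimal $L$-degree in $X_\lambda$. It satisfies $\lambda\cdot\beta=0$, and the argument above gives a non-zero effective cycle. Its limit is non-zero, because every $\mathbb C^*$-orbit has a limit point in $X$. So $\mathsf G_\beta\neq0$, and some $\beta/k$ is a root. ∎

## Chapter VI. Proofs of the Exercises

*Proof of Exercise 1.5.* Locally, embed the moduli space, with ideal $I$, in a space smooth over the base. Let $\mathbb L$ be the truncated relative cotangent complex. The obstruction to extending the identity map to the first infinitesimal neighborhood is the composite $\mathbb T^\vee\to\mathbb L\to I/I^2[1]$.

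Since $h^{-1}(\mathbb L)\subset I/I^2$, the hypothesis says that $\mathcal L^{-1}[1]\to\mathbb T^\vee\to\mathbb L$ vanishes on $h^{-1}$. As $\mathbb L$ has no cohomology in lower degrees, this map is zero. Therefore $\mathbb T^\vee\to\mathbb L$ factors through $(\mathbb T^{\rm red})^\vee$. The new map is still bijective on $h^0$ and surjective on $h^{-1}$, and its source has amplitude $[-1,0]$ because $\sigma$ is surjective. The last claim is the excess intersection formula. ∎

*Proof of Exercise 1.6.* There is a finite surjective map $h:Q\to\mathcal M$ from a scheme (Edidin–Hassett–Kresch–Vistoli 2001, Theorem 2.7). Apply the exact sequence of Kimura (1992, Theorem 1.8) to the approximations that define equivariant Chow groups. It shows that
$$A_*(Q\times_{\mathcal M}Q)\xrightarrow{\ \mathrm{pr}_{1*}-\mathrm{pr}_{2*}\ }A_*(Q)\xrightarrow{\ h_*\ }A_*(\mathcal M)\to0$$
is exact. So $(eh)_*$ factors uniquely through $h_*$. Replacing $Q$ by $Q\sqcup Q'$ proves the required property for any other finite map $Q'\to\mathcal M$.

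Over a discrete valuation ring, choose $h$ over that ring. Specialization commutes with $h_*$ and with $(eh)_*$, hence with $e_*$. ∎

*Proof of Exercise 2.2.* We have $H^i(X,\mathcal O)=H^i(X,L)=0$ for $i>0$, because $K_X$ is trivial. Kaledin (2008, Lemmas 2.2, 2.4, 2.5) constructs a smooth formal deformation of $(X,L)$ over $\mathbb C[[t]]$ with two properties.

- The $\mathbb G_m$-torsor of $L$ carries an invariant 1-form, with symplectic differential, whose value on the Euler field is $t$. Pulling it back by local sections gives a formal $t$-connection with non-degenerate $d\theta_i$.
- The deformation is the completion of a scheme $\mathcal X'$, projective over its ring of global functions $\widehat A$. The map $\mathcal X'\to\operatorname{Spec}\widehat A$ is an isomorphism where $t\neq0$.

Thus $\widehat A/t=\mathcal O(X_0)$, and $\widehat A$ has smooth rigid generic fiber. By Elkik (1973, Théorème 7), such a ring is the $t$-adic completion of a finitely generated $\mathbb C[t]$-algebra $A$.

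The finite module $H^0(\mathcal X',L)$ is invertible where $t\ne0$. By Elkik (1973, Théorème 3), a finite module that is locally free away from $t=0$ descends to the henselization of $(A,t)$. After replacing $\operatorname{Spec}A$ by an étale neighborhood of $X_0$, our module therefore comes from an $A$-module $P$ that is invertible where $t\neq0$.

Let $\mathcal X$ be the schematic closure of $\{t\ne0\}$ in $\mathbb P(P)$, and let $L=\mathcal O(1)$. Sections of $L$ lift from $X$ to $\mathcal X'$, so $\mathcal X'$ has the same description over $\widehat A$. Flat base change gives $\mathcal X\otimes_A\widehat A=\mathcal X'$. After shrinking $\operatorname{Spec}A$ around $X_0$, the scheme $\mathcal X$ is smooth over $\mathbb A^1$.

The obstruction to a $t$-connection is $t$ times the Atiyah class of $L$. It lies in $H^1(\mathcal X,\Omega^1_{\mathcal X/\mathbb A^1})$, a finite module supported at $t=0$. It vanishes on the completion, so it vanishes by the theorem on formal functions.

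The $t$-connections form a torsor under $H^0(\mathcal X,\Omega^1_{\mathcal X/\mathbb A^1})$. By the same theorem, one of them agrees with the formal one modulo $t$. Its 2-form is non-degenerate after a further shrinking. Finally, keep the connected component of $\mathcal X$ that contains $X$, and let $\mathcal X_0$ be its affinization. ∎

*Proof of Exercise 3.1.* Étale locally over a base ring $A$, the curve is $A[x]$ or $A[x,y]/(xy-a)$. The structure sheaf has the $A$-basis $1,x^i,y^i$, and $\mathcal O_{C'}$ is spanned by the elements with $p\mid i$. So $\mathcal B$ is flat. On a geometric fiber, it is the direct sum of the corresponding sheaves on the components.

On $\mathbb P^1$, the sheaf $\mathcal B$ is a vector bundle of rank $p-1$ with no cohomology, so it is $\mathcal O(-1)^{\oplus(p-1)}$. Let $x'=x^p$ be the coordinate on $C'$. For $0<i,j<p$, the form $\operatorname{Tr}(x^i\,dx^j)$ equals $j\,dx'$ if $i+j=p$, and is $0$ otherwise. This proves (a).

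A map factors through $F$ exactly when the pull-backs of local functions vanish in $\mathcal B$, and the factorization is then unique. Over an algebraically closed field, this means that the differential vanishes on every component. Over a discrete valuation ring, vanishing on the generic fiber implies vanishing everywhere, by flatness of $\mathcal B$. So $i$ is a proper monomorphism, hence a closed embedding. ∎

*Proof of Exercise 3.4.* Let $\mathfrak W$ be the stack of curves in $\mathfrak M$ with an ample line bundle of a fixed degree $e$, trivialized at the first marked point. It is étale and representable over $\mathfrak M$. For suitable $e$, the bundle $K_C(x_1+x_2)\otimes g^*L^3$, normalized at $x_1$, defines a map $M'\to\mathfrak W$. Then $\Phi$ is a base change of the Frobenius morphism of $\mathfrak W$.

Choosing a basis of sections presents $\mathfrak W$ as $[H/G]$ over $\mathbb F_p$. Here $H$ is smooth, $G=GL_{e+1}$, and $\dim H-\dim G=-1$.

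The group $A_*(M')$ is spanned by the images of integral schemes $Q$ finite over $M'$. By Exercise 1.6 and flat base change, it suffices to show that $Q\times_{M'}Z\to Q$ has degree $1/p$. This can be checked on a dense open subset of $Q$, where the map to $\mathfrak W$ lifts to $H$.

The base change to $H$ of the Frobenius of $\mathfrak W$ is $[H/G_1]\to H$, where $G_1$ is the Frobenius kernel of $G$. The map $H\to[H/G_1]$ is finite flat of degree $p^{\dim G}$. The composite $H\to H$ is Frobenius, which is finite flat of degree $p^{\dim H}$. Both statements survive base change to $Q$, so the degree is $p^{\dim H-\dim G}=1/p$. ∎

*Proof of Exercise 4.1.* Choose a formal arc $a(u)$ in $\mathcal X$, transverse to $X$ at $a(0)=x$, whose generic point lies in $U$. Let $e$ be the order of vanishing of the Jacobian of $\rho$ along $a$. For $K\gg e$, choose a polynomial map $b(u)$ of degree exactly $K$ with $b\equiv\rho a$ modulo $u^K$.

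By Hensel's lemma, $b=\rho a'$ for an arc $a'\equiv a$ modulo $u^{K-e}$. For large $K$, the arc $a'$ is still transverse to $X$ at $x$, has its generic point in $U$, and has Jacobian order $e$.

Since $\rho$ is étale on $U$, the arc $a'$ lies on an algebraic curve in $\mathbb A^1\times_{\mathbb P}\mathcal X$. It is a formal section of the normalization of that curve over $\mathbb A^1$. So the normalization is an étale neighborhood of $0$ on which $b$ lifts to $\mathcal X$. After shrinking this neighborhood, the lift sends the complement of $0$ into $U$. It therefore glues with $b:\mathbb P^1\setminus0\to\mathbb P\subset E$ to give $f_0$. The two degrees in the statement are $K$ and $e$.

Now let $f$ be any map with $f(\infty)\in\mathbb P$, whose two degrees satisfy $K\geq e$. Then $f^*T_E$ is a subsheaf of colength $e$ in $(\rho f)^*T_{\mathbb P}$. By the Euler sequence, all summands of the latter have degree at least $K$. So all summands of $f^*T_E$ have degree at least $K-e\geq0$. ∎

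*Proof of Exercise 5.1.* For large $d$, write $a_d=\sum_iP_i(d)\gamma_i^d$, with distinct $\gamma_i\in\mathbb C^*$ and non-zero polynomials $P_i$. Such an expression is unique.

Fix a prime $p$ for which $a_{pd}=a_d$. By uniqueness, each $\gamma_i$ is the $p$-th power of some $\gamma_j$. So the $p$-th power map permutes the $\gamma_i$. For some $m\geq1$ we then have $\gamma_i^{p^m}=\gamma_i$ and $P_i(p^md)=P_i(d)$. Thus the $P_i$ are constant, and $\gamma_i^N=1$ for some $N$. In particular, $a_d$ has period $N$ for large $d$.

Given any $d$, let $c=\gcd(d,N)$. By Dirichlet's theorem there are arbitrarily large primes $p,p'$ with $pd\equiv c$ and $p'\equiv1$ modulo $N$. Then $a_d=a_{pd}=a_{p'c}=a_c$.

If $d\nmid N$, choose a prime $\ell$ that occurs in $d$ to a higher power than in $N$. In $\sum_{k\mid d}\mu(k)a_{d/k}$, the terms for $k$ and $\ell k$ cancel whenever $\ell\nmid k$. So the sum is $0$. ∎
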